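\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\loc}{\mathrm{loc}}

\title[Poisson kernels without Ahlfors regularity]{The two-phase problem for Poisson kernels without Ahlfors regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider two disjoint domains in $\R^n$, $n\ge3$, whose common boundary has locally finite surface measure. We prove that if the logarithms of both Poisson kernels have vanishing mean oscillation, then the domains are vanishing chord-arc. This was known for Ahlfors regular boundaries. Here local Ahlfors regularity is a conclusion, and no doubling, flatness or capacity density condition is assumed. We also bound the chord-arc constant by a dimensional multiple of the BMO constant, which is the optimal rate. The same method gives a partial regularity theorem when only the ratio of the two harmonic measures is controlled.
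\end{abstract}

\maketitle

\section{Introduction}

The oscillation of a Poisson kernel is closely tied to the shape of the boundary that carries it. Kenig and Toro \cite{KT97,KT99,KT03} showed that a sufficiently flat chord-arc domain has its unit normal in $VMO$ exactly when the logarithm of its Poisson kernel is in $VMO$. The two-phase problem asks how many of these geometric hypotheses can be traded for information from the other side of the boundary. We show that all of them can.

Let $k^\pm$ be the Poisson kernels of two complementary domains, and suppose that $\log k^\pm\in VMO_\loc$. That the normal then belongs to $VMO_\loc$ was proved by Kenig and Toro \cite{KT06} for two-sided chord-arc domains, and by Bortz and Hofmann \cite{BH} for uniformly rectifiable boundaries. Bortz, Engelstein, Goering, Toro and Zhao \cite[Theorem 1.1]{BEGTZ} assumed only that the boundary is Ahlfors regular, and concluded that both domains are vanishing chord-arc. Ahlfors regularity supports each stage of their proof: the John--Nirenberg inequality, the estimates for Green functions, the singular integrals, and the passage from the normal to flatness.

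We replace it by local finiteness of surface measure, which is needed to state the hypothesis. Below, $n\ge3$ and $\omega^\pm$ is the harmonic measure of $\Omega^\pm$ with a fixed pole $X^\pm\in\Omega^\pm$.

\begin{theorem}\label{t:main}
Let $\Omega^\pm\subset\R^n$ be disjoint domains with a common boundary $\partial\Omega$, and suppose that $\sigma=\Hn|_{\partial\Omega}$ is locally finite. Consider the statements:
\begin{itemize}
\item[(i)] $\Omega^\pm$ are vanishing chord-arc in $\R^n$ (Definition \ref{d:cad});
\item[(ii)] for some choice of poles, $\omega^\pm=k^\pm\sigma$ with $\log k^\pm\in VMO_\loc(\sigma)$.
\end{itemize}
Then \emph{(ii)} implies \emph{(i)}. If $\partial\Omega$ is compact, the two are equivalent.
\end{theorem}

Statement (i) includes that $\partial\Omega$ is locally Ahlfors regular and that $\Omega^-=\R^n\setminus\overline{\Omega^+}$. The new implication is (ii)$\Rightarrow$(i); the converse is quoted from earlier work. Both kernels are needed. Lewis and Vogel \cite{LV91} constructed bounded domains other than balls with constant Poisson kernel, and by \cite{LV02} their boundaries cannot be Ahlfors regular.

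The implication has a sharp quantitative form.

\begin{theorem}\label{t:quant}
There are $\kappa_0,C>0$, depending only on $n$, with the following property. Let $\Omega^\pm$ and $\sigma$ be as in Theorem \ref{t:main}. If $\omega^\pm=k^\pm\sigma$ and $\log k^\pm\in BMO_\loc(\sigma)$ with constant $\kappa\in(0,\kappa_0]$, then $\Omega^\pm$ are $C\kappa$-chord-arc in $\R^n$.
\end{theorem}

In the quantitative theorem of \cite{BEGTZ} the threshold depends on the Ahlfors regularity constant and on the poles, and the proof yields a fractional power of $\kappa$. The linear rate cannot be improved (Remark \ref{r:sharp}).

A related problem concerns the ratio $d\omega^-/d\omega^+$. When its logarithm is in $VMO$, blow-ups are zero sets of harmonic polynomials. See \cite{KT06,Bad,BET} for two-sided NTA domains and \cite{AM} for more general ones. Building on Prats and Tolsa \cite{PT}, Tolsa and Toro \cite{TT} proved that a bounded, two-sided NTA, sufficiently Reifenberg flat domain satisfying this condition is chord-arc with normal in $VMO$. For general domains, mutual absolute continuity of $\omega^\pm$ is known to give their rectifiability \cite{AMT,AMTV}. Our method gives the conclusion of Tolsa and Toro on an open set of full measure, without their geometric hypotheses.

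\begin{theorem}\label{t:ratio}
Let $\Omega^\pm\subset\R^n$ be disjoint domains with a common boundary $\partial\Omega$. Suppose that $\omega^\pm$ are mutually absolutely continuous and that $\log(d\omega^-/d\omega^+)\in VMO_\loc(\omega^+)$. Put
\[
\Gamma=\Big\{x\in\partial\Omega:\ \liminf_{r\to0}\frac{\log\omega^+(B(x,r))}{\log r}<n\Big\}.
\]
Then $\omega^\pm(\partial\Omega\setminus\Gamma)=0$, and $\Omega^\pm$ are vanishing chord-arc in an open set $V$ with $V\cap\partial\Omega=\Gamma$.
\end{theorem}

Section \ref{s:prelim} contains the definitions and a John--Nirenberg inequality that needs doubling on only one ball. Section \ref{s:flat} proves a local regularity theorem for pairs of subharmonic functions. We blow up to a harmonic function as in \cite{KT06,KPT,AM}, and flatness passes to smaller scales, in the spirit of \cite{Bad}. A De Giorgi type iteration supplies the convergence of boundaries that is usually obtained from an NTA or capacity condition.

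The main step is a bound for the area of a flat boundary. The Alt--Caffarelli--Friedman formula controls the density ratios of harmonic measure from above, as in \cite{KPT,AMT}. A Rellich inequality, a tool used for Poisson kernels in \cite{JK,KT97}, controls their averages from below. The two bounds agree to leading order, so the ratios are almost constant. This replaces the Riesz transform theory and the corona decomposition of \cite{PT,TT}.

In Section \ref{s:appl} we recover Ahlfors regularity by examining balls of nearly maximal surface measure. We then prove the linear estimate, using the idea from \cite{BH} of comparing the two phases through layer potentials, and deduce the three theorems.

\section{Preliminaries}\label{s:prelim}

Balls are open, $B_r=B(0,r)$, and $\alpha$ is the volume of the unit ball of $\R^{n-1}$. Constants $c,C$ depend only on $n$ unless stated otherwise. For a real function $H$ we write $H^\pm=\max(\pm H,0)$. The fundamental solution of $-\Delta$ is $\mathcal E$.

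\begin{definition}
Let $\mu$ be a Radon measure on an open set $U$, and let $f\in L^1_\loc(\mu)$. We write $f\in BMO_\loc(\mu)$ \emph{with constant $\kappa$} if, for each compact $K\subset U$, all sufficiently small balls $B$ centered on $K\cap\spt\mu$ satisfy $\fint_B|f-\fint_Bf\,d\mu|\,d\mu\le\kappa$. If this holds for every $\kappa>0$, we write $f\in VMO_\loc(\mu)$.
\end{definition}

\begin{definition}\label{d:cad}
Disjoint open sets $D^\pm$ \emph{split} an open set $V$ if
\[
V\cap\partial D^+=V\cap\partial D^-=V\setminus(D^+\cup D^-)=:\Sigma,
\]
the measure $\sigma=\Hn|_\Sigma$ is locally finite in $V$, and $\sigma$-almost every point lies in the reduced boundary of $D^+$. The unit normal $\nu$ pointing into $D^+$ then satisfies
\begin{equation}\label{e:GG}
\int_{D^+}\nabla\phi=-\int\phi\,\nu\,d\sigma,\qquad\phi\in C_c^\infty(V).
\end{equation}
A ball $B=B(x,r)\subset V$ with $x\in\Sigma$ is \emph{$\delta$-regular} if for some unit vector $e$,
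\begin{itemize}
\item[(R1)] $\{z\in B:\pm(z-x)\cdot e>\delta r\}\subset D^\pm$;
\item[(R2)] $(1-\delta)\alpha r^{n-1}\le\sigma(B)\le(1+\delta)\alpha r^{n-1}$;
\item[(R3)] $\fint_B|\nu-e|^2\,d\sigma\le\delta^2$.
\end{itemize}
The sets $D^\pm$ are \emph{$\delta$-chord-arc in $V$} if they split $V$ and, for each compact $K\subset V$, all sufficiently small balls centered on $K\cap\Sigma$ are $\delta$-regular. They are \emph{vanishing chord-arc in $V$} if this holds for every $\delta>0$.
\end{definition}

Condition (R1) gives Reifenberg flatness with separation, (R2) gives local Ahlfors regularity, and (R3) controls the $BMO$ norm of $\nu$. Thus, for domains with compact or Ahlfors regular boundary, vanishing chord-arc in $\R^n$ implies vanishing chord-arc in the sense of \cite{BEGTZ}.

We use basic potential theory \cite{AG}, and Besicovitch's covering and differentiation theorems and the maximal inequality for Radon measures \cite{Mat}. We also need the following three facts.

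\emph{Densities} \cite[Theorem 2.56]{AFP}. Let $\lambda$ be a Radon measure, $A$ a Borel set, and $\theta^*(x)=\limsup_{r\to0}\lambda(B(x,r))/(\alpha r^{n-1})$. Then
\begin{equation}\label{e:dens}
\begin{aligned}
\theta^*\ge t\text{ on }A&\ \Longrightarrow\ \lambda(A)\ge t\,\Hn(A),\\
\theta^*\le t\text{ on }A&\ \Longrightarrow\ \lambda(A)\le2^{n-1}t\,\Hn(A).
\end{aligned}
\end{equation}

\emph{Energy.} If $u\ge0$ is subharmonic in $B_{2r}$, then $\Delta u^2\ge2|\nabla u|^2$, and so
\begin{equation}\label{e:energy}
\int_{B_r}|\nabla u|^2|z|^{2-n}\,dz\le C\sup_{B_{2r}}u^2.
\end{equation}

\emph{Monotonicity} \cite{ACF}. Let $u^\pm\ge0$ be continuous and subharmonic in $B(y,R)$, with $u^+u^-=0$ and $u^\pm(y)=0$. Put
\[
I^\pm(y,s)=s^{-2}\int_{B(y,s)}|\nabla u^\pm|^2|z-y|^{2-n}\,dz.
\]
Then $I^+(y,s)I^-(y,s)$ is nondecreasing for $0<s<R$.

\begin{definition}
A \emph{triple} $(u^+,u^-,\mu)$ in an open set $U$ consists of subharmonic functions $u^\pm\ge0$ and a Radon measure $\mu$ such that $u^+u^-=0$ almost everywhere and
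\[
\omega^\pm:=\Delta u^\pm=k^\pm\mu,\qquad 0<k^\pm<\infty\quad\mu\text{-a.e.}
\]
We write $\Sigma=\spt\mu$, $D^\pm=\{u^\pm>0\}$ and $\Theta^\pm(x,r)=\omega^\pm(B(x,r))/(\alpha r^{n-1})$.
\end{definition}

Since $u^\pm$ are locally bounded, $\omega^\pm$ and $\mu$ vanish on polar sets. Points are polar, and so is the intersection of two distinct spheres. Hence each of these measures has the following property:
\begin{equation}\label{e:spheres}
\text{it has no atoms and charges at most countably many spheres.}
\end{equation}

\begin{definition}
A function $f$ is \emph{$\eps$-steady} in an open set $W$, with respect to $\mu$, if for every ball $B\subset W$ centered on $\spt\mu$ there is $a_B\in\R$ with
\[
\mu(\{x\in B:|f(x)-a_B|>\eps\})\le\eps\,\mu(B).
\]
\end{definition}

Mean oscillation at most $\eps^2$ on all such balls implies $\eps$-steadiness, with $a_B$ the mean. The next lemma is proved in Appendix \ref{s:JN}. It combines the approach to $BMO$ in \cite{Str} with the use of Besicovitch's theorem in \cite{MMNO}; see also \cite{Ler}.

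\begin{lemma}\label{l:JN}
Given $M\ge2$ there is $\eps_0=\eps_0(n,M)>0$ with the following property. Let $\mu$ satisfy \eqref{e:spheres}, and let $B$ be a ball centered on $\spt\mu$ with $\mu(5B)\le M\mu(B)<\infty$. If $f$ is $\eps$-steady in $5B$ and $\eps\le\eps_0$, then
\[
\mu(\{x\in B:|f(x)-a_{5B}|>t\eps\})\le Ce^{-ct}\mu(5B),\qquad t>0.
\]
In particular, for fixed $M$, $p\in\R$ and $q\ge1$, we have $\fint_B|e^{p(f-a_{5B})}-1|^q\,d\mu=O(\eps^q)$ as $\eps\to0$.
\end{lemma}

\section{Flatness and Area from Control on Growth}\label{s:flat}

In this section the reference measure $\mu$ of a triple is arbitrary. The goal is Theorem \ref{t:eps}.

\subsection{Compactness}

We first show that a phase which is small, in a ball where the other phase is not, must disappear from a smaller ball.

\begin{lemma}\label{l:clear}
Let $u,v\ge0$ be subharmonic near $\overline{B_1}$, with $uv=0$ almost everywhere. Suppose that $\fint_{B_{1/2}}u\ge1/M$ and that $\Delta u(A)\le M(\Delta v(A))^{1/2}$ for all Borel sets $A\subset B_1$. If $\int_{B_1}v$ is small enough in terms of $n$ and $M$, then $v=0$ in $B_{1/2}$.
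\end{lemma}

\begin{proof}
Put $m(\rho)=\int_{B_\rho}v$ and let $1/2\le\rho<\rho+2\tau\le1$. In $B_{\rho+\tau}$ write $u=h-p$, where $h\ge u$ is harmonic and $p$ is the Green potential of $\Delta u$. Then $h(0)\ge1/M$, so $h\ge c\tau/M$ on $B_\rho$ by Harnack's inequality. Also,
\[
\int_{B_{\rho+\tau}}p\le C\Delta u(B_{\rho+\tau})\le CM\big(\tau^{-2}m(\rho+2\tau)\big)^{1/2}.
\]
Almost everywhere on $\{v>0\}$ we have $p=h$. Hence
\[
|\{v>0\}\cap B_\rho|\le CM^2\tau^{-2}m(\rho+2\tau)^{1/2}.
\]
Since $\sup_{B_\rho}v\le C\tau^{-n}m(\rho+2\tau)$, the numbers $m_i=m(\frac12+2^{-i-1})$ satisfy
\[
m_{i+1}\le CM^2\,2^{(n+2)i}m_i^{3/2}.
\]
If $m_0$ is small, then $m_i\to0$.
\end{proof}

The \emph{rescaling} of a triple at a ball $B(x,r)$ centered on $\Sigma$ is
\[
\tilde u^\pm(z)=\frac{u^\pm(x+rz)}{r\,\Theta^\pm(x,r)},\qquad\tilde\mu(A)=\alpha\,\frac{\mu(x+rA)}{\mu(B(x,r))}.
\]
It satisfies $\tilde\mu(B_1)=\tilde\omega^\pm(B_1)=\alpha$. A sequence of triples in open sets $U_j\supset\overline{B_{L_j}}$, with $L_j\to\infty$, is \emph{normalized} if:
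\begin{itemize}
\item $0\in\Sigma_j$ and $\mu_j(B_1)=\omega_j^\pm(B_1)=\alpha$;
\item $\log k_j^\pm$ are $\eps_j$-steady in $B_{L_j}$ with respect to $\mu_j$, where $\eps_j\to0$;
\item $\limsup_j\mu_j(B_R)<\infty$ for every $R$.
\end{itemize}

\begin{lemma}\label{l:comp}
Every normalized sequence has a subsequence for which the following hold, with an entire harmonic function $H\not\equiv0$ such that $H(0)=0$.
\begin{itemize}
\item[(a)] $\int_{B_R}|(k_j^\pm)^p-1|^q\,d\mu_j\to0$ for all $R>0$, $p\in\R$ and $q\ge1$.
\item[(b)] $u_j^\pm\to H^\pm$ locally uniformly and in $W^{1,2}_\loc$. The measures $\mu_j$ and $\omega_j^\pm$ converge weakly to $\mu_H:=\Delta H^+$.
\item[(c)] Each compact subset of $\{\pm H>0\}$ lies in $D_j^\pm\setminus\Sigma_j$ for large $j$. Each zero of $H$ is a limit of points of $\Sigma_j$.
\item[(d)] If $\limsup_j\mu_j(B_R)\le AR^\beta$ for all $R\ge1$, with fixed $A$ and $\beta<n$, then $H(z)=z\cdot e$ for a unit vector $e$.
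\end{itemize}
\end{lemma}

\begin{proof}
Let $R\ge2$. Lemma \ref{l:JN} gives (a) with $k_j^\pm/a_j^\pm$ in place of $k_j^\pm$, for some constants $a_j^\pm>0$. The normalization on $B_1$ forces $a_j^\pm\to1$, which proves (a).

In $B_{2R}$ write $u_j^\pm=h_j^\pm-p_j^\pm$, where $h_j^\pm\ge0$ are harmonic and the Green potentials $p_j^\pm$ are bounded in $L^1$. Suppose that $h_j^+(0)\to\infty$ along a subsequence. By Harnack's inequality, $|\{u_j^+=0\}\cap B_R|\to0$, and so $|\{u_j^->0\}\cap B_R|\to0$. Then $h_j^-=p_j^-$ on at least half of $B_R$, so $h_j^-$ is bounded on $B_R$, again by Harnack's inequality. It follows that $\int_{B_R}u_j^-\to0$, contradicting $\omega_j^-(B_1)=\alpha$. The same argument applies with the signs reversed.

Thus $u_j^\pm$ are locally uniformly bounded, and a subsequence converges in $L^1_\loc$ to subharmonic functions $v^\pm\ge0$. We have $v^+v^-=0$ almost everywhere, and $\Delta v^+=\Delta v^-=\lim\mu_j$ by (a). Hence $H=v^+-v^-$ is harmonic and $v^\pm=H^\pm$. Since $\mu_H(\overline{B_1})\ge\alpha$, we have $H\not\equiv0$.

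For Borel sets $A\subset B_R$,
\[
\omega_j^\pm(A)\le\Big(\int_{B_R}\frac{(k_j^\pm)^2}{k_j^\mp}\,d\mu_j\Big)^{1/2}\omega_j^\mp(A)^{1/2},
\]
and the integral is bounded by (a). So Lemma \ref{l:clear} applies in a small ball about any point where $\pm H>0$. In a neighborhood of that point and for large $j$, we get $u_j^\mp=0$. Consequently $\mu_j=0$ there, and $u_j^\pm$ is harmonic and converges uniformly. This gives the first part of (c), and also $H(0)=0$. The second part holds because $\spt\mu_H=\{H=0\}$, by the maximum principle.

If $H(z)=0$, then
\[
\limsup_j\sup_{B(z,\rho)}u_j^\pm\le2^n\fint_{B(z,2\rho)}H^\pm=O(\rho).
\]
So the convergence is locally uniform everywhere. Convergence of the gradients follows by applying
\[
\int\phi|\nabla w|^2=-\int\phi\,w\Delta w+\frac12\int w^2\Delta\phi,\qquad\phi\in C_c^\infty,
\]
to mollifications of $u_j^\pm-H^\pm$.

Under the hypothesis of (d),
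\[
\fint_{\partial B_R}|H|=2\fint_{\partial B_R}H^+=c\int_0^R\mu_H(B_s)s^{1-n}\,ds=o(R^2).
\]
Hence $H$ is linear, and $\mu_H=|\nabla H|\,\Hn|_{\{H=0\}}$ charges no sphere. Therefore $\mu_H(B_1)=\alpha$, which gives $|\nabla H|=1$.
\end{proof}

\subsection{Good balls}

\begin{definition}
Let $J\ge1$ be an integer. A ball $B(x,r)$ centered on $\Sigma$ is \emph{$J$-good} if $\overline{B(x,2^Jr)}\subset U$, the functions $\log k^\pm$ are $1/J$-steady in $B(x,2^Jr)$, and
\begin{equation}\label{e:good}
\mu(B(x,2^ir))\le2^{n-1/2}\mu(B(x,2^{i-1}r)),\qquad1\le i\le J.
\end{equation}
A sequence of balls, each with its own triple, is \emph{flat} if the $j$th ball is $J_j$-good and $J_j\to\infty$.
\end{definition}

The rescalings of a flat sequence are normalized and satisfy the hypothesis of Lemma \ref{l:comp}(d). Along a subsequence we therefore have
\begin{equation}\label{e:flat}
H(z)=z\cdot e,\qquad\mu_H=\Hn|_P,\qquad P=e^\perp.
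\end{equation}
In that case $\mu_j(B(y_j,s_j))\to\mu_H(B(y,s))$ whenever $y_j\to y$ and $s_j\to s>0$, and the same is true for $\omega_j^\pm$.

\begin{lemma}\label{l:good}
Let $J\ge1$.
\begin{itemize}
\item[(a)] There is $J'=J'(n,J)$ such that, if $B(x,r)$ is $J'$-good, then every ball $B(y,s)$ with $y\in\Sigma\cap B(x,Jr)$ and $0<s\le Jr$ is $J$-good.
\item[(b)] For a subsequence as in Lemma \ref{l:comp}, there are $\rho>0$ and bounded points $z_j\in\Sigma_j$ such that $B(z_j,\rho)$ is $J$-good for large $j$ and $\liminf_j\mu_j(B(z_j,\rho))>0$. If $H$ is linear, $B_1$ is $J$-good for large $j$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By \eqref{e:flat} and compactness, there is $J_0$ such that every $J_0$-good ball also satisfies \eqref{e:good} for $i=0$. We may assume $J\ge J_0$. Then the concentric half of a $J$-good ball is $J$-good, so it suffices to treat $Jr/2\le s\le Jr$.

If the claim failed for every $J'$, rescaling would give \eqref{e:flat} and balls $B(y_j,s_j)$ that are not $J$-good, with $y_j\to y\in P$ and $s_j\to s>0$. But each ratio of measures in \eqref{e:good} tends to $2^{n-1}$ for these balls, a contradiction.

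(b) By Hopf's lemma, $H$ has a zero $z$ with $\nabla H(z)\ne0$. Near $z$ the zero set is smooth and $\mu_H=|\nabla H|\,\Hn|_{\{H=0\}}$. For small $\rho$, the measure $\mu_H$ therefore satisfies \eqref{e:good} strictly at $B(z,\rho)$ and does not charge the spheres involved. Take $z_j\in\Sigma_j$ with $z_j\to z$. If $H$ is linear, we may take $z_j=0$ and $\rho=1$.
\end{proof}

For $t>0$ and $y\in\Sigma$, set $S_t=\{z:t<\dist(z,\Sigma)<2t\}$ and
\[
\Lambda(y,t)=\frac1t\int_{S_t\cap B(y,3t)}\frac{|\nabla u^+(z)|^2}{\omega^+(B(z,3t))}\,dz.
\]

\begin{lemma}\label{l:props}
Let $c_n=\frac12\int_{B_1}|z|^{2-n}dz$. Given $\eta\in(0,1)$, there is $J$ such that every $J$-good ball $B(y,s)$ has these properties.
\begin{itemize}
\item[(a)] $|\Theta^\pm(y',s')/\Theta^\pm(y,s)-1|\le\eta$ for $y'\in\Sigma\cap B(y,5s)$ and $s/5\le s'\le5s$.
\item[(b)] $\sup_{B(y,s)}u^\pm\le2s\,\Theta^\pm(y,s)$.
\item[(c)] $|I^\pm(y,s)/(c_n\Theta^\pm(y,s)^2)-1|\le\eta$.
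\item[(d)] For some unit vector $e$, the set $\{z\in B(y,2s):\pm(z-y)\cdot e>\eta s\}$ lies in $D^\pm$. Each $z\in B(y,2s)$ with $\dist(z,\Sigma)\ge s$ lies in $D^+\cup D^-$.
\item[(e)] $|\Lambda(y,s)/\Theta^+(y,s)-1|\le\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
The statements are invariant under rescaling, so it is enough to verify them for $B_1$ and large $j$ in the situation \eqref{e:flat}. Parts (a), (b) and (d) follow directly from Lemma \ref{l:comp}. For (c), use the $W^{1,2}$ convergence outside a small ball $B_\rho$ and \eqref{e:energy} inside it. For (e), note that $\omega_j^+(B(z,3))\to\Hn(P\cap B(z,3))$ locally uniformly in $z$. Hence
\begin{equation}\label{e:Lambda}
\Lambda_j(0,1)\longrightarrow\int_{B_3\cap\{1<z\cdot e<2\}}\frac{dz}{\alpha\,(9-(z\cdot e)^2)^{(n-1)/2}}=1.\qedhere
\end{equation}
\end{proof}

\subsection{The area estimate}

The quantity $\Lambda$ arises from the Rellich field
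\[
T=|\nabla u^+|^2e-2(\partial_eu^+)\nabla u^+,\qquad|e|=1.
\]
This field is divergence free off $\Sigma$, and $|T|=|\nabla u^+|^2$. Let $0\le\phi\in C_c^\infty(U)$, and for small $t$ put
\[
\chi_t=\min\big\{1,(\dist(\cdot,\Sigma)/t-1)^+\big\},\qquad\phi_t(y)=\sup_{B(y,3t)}\phi.
\]
We integrate by parts, insert $1=\omega^+(B(z,3t))^{-1}\int_{B(z,3t)}d\omega^+$, and apply Fubini's theorem:
\begin{equation}\label{e:Rellich}
\int\chi_t\,T\cdot\nabla\phi=-\int\phi\,T\cdot\nabla\chi_t\le\frac1t\int_{S_t}\phi|\nabla u^+|^2\le\int\phi_t\,\Lambda(\cdot,t)\,d\omega^+.
\end{equation}
This requires no regularity of $\Sigma$.

\begin{theorem}\label{t:eps}
For every $\delta>0$ there is $J(\delta)$, depending only on $n$ and $\delta$, such that each $J(\delta)$-good ball $B$ has the following properties. The functions $u^\pm$ are continuous in $B$ and vanish on $\Sigma\cap B$. The sets $D^\pm$ split $B$ along $\Sigma$, the measures $\mu$ and $\sigma=\Hn|_\Sigma$ are mutually absolutely continuous in $B$, and $B$ is $\delta$-regular.
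\end{theorem}

\begin{proof}
It suffices to prove this for $B_1$ and large $j$, along a rescaled flat sequence satisfying \eqref{e:flat}. We drop the index $j$. The symbol $o(1)$ denotes a quantity that tends to zero as $j\to\infty$, uniformly in the other variables. By Lemma \ref{l:good}(a), properties (a)--(e) of Lemma \ref{l:props} hold with $\eta=o(1)$ for all $y\in\Sigma\cap B_{30}$ and $s\le30$.

\emph{Step 1: the two sides.} By (a) and (b), $\sup_{B(y,s)}u^\pm\to0$ as $s\to0$ for each such $y$. So $u^\pm$ are continuous in $B_{30}$ and vanish on $\Sigma$ there. Applying (d) at a nearest point of $\Sigma$ gives $B_2\setminus\Sigma\subset D^+\cup D^-$. By (d) again, both $D^\pm$ have positive lower Lebesgue density at every point of $\Sigma\cap B_2$.

\emph{Step 2: an upper bound for $\Theta^+$.} Let $y\in\Sigma\cap B_2$ and $t\le1$. The monotonicity formula, together with (c) and (a), gives
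\[
\Theta^+(y,t)\Theta^-(y,t)\le(1+o(1))\,\Theta^+(y,1)\Theta^-(y,1)=1+o(1).
\]
On the other hand,
\[
\frac{\Theta^+(y,t)}{\Theta^-(y,t)}=\fint_{B(y,t)}\frac{k^+}{k^-}\,d\omega^-\le1+m(y),\qquad m(y):=\sup_{t\le1}\fint_{B(y,t)}\Big|\frac{k^+}{k^-}-1\Big|\,d\omega^-.
\]
By Lemma \ref{l:comp}(a), $k^+/k^--1\to0$ in $L^2(B_3,\omega^-)$. The maximal inequality gives $m\to0$ in $L^2(B_2,\omega^-)$, and then $\int_{B_2}m\,d\omega^+=o(1)$ by the Cauchy--Schwarz inequality. Multiplying the two displayed bounds, we obtain
\begin{equation}\label{e:upper}
\int_{B_2}\ \sup_{t\le1}\big(\Theta^+(y,t)-1\big)^+\,d\omega^+(y)=o(1).
\end{equation}
In particular $\sup_{t\le1}\Theta^+(y,t)<\infty$ for $\omega^+$-almost every $y\in B_2$. By \eqref{e:dens}, $\omega^+\ll\sigma$ in $B_2$.

\emph{Step 3: $\Theta^+$ is almost constant.} We claim that
\begin{equation}\label{e:L1}
\sup_{0<t\le1}\int_{B_1}|\Theta^+(\cdot,t)-1|\,d\omega^+=o(1).
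\end{equation}
Consider any sequence $t=t_j\in(0,1]$. If $t_j$ is bounded below, the integrand tends to zero uniformly by \eqref{e:flat}. So we may assume $t_j\to0$.

Fix $\phi\in C_c^\infty(B_2)$ with $0\le\phi\le1$ and $\phi=1$ on $B_1$, and use the vector $e$ of \eqref{e:flat} in \eqref{e:Rellich}. We have $\chi_t\to1$ off $P$, and $T\to-e\,1_{\{z\cdot e>0\}}$ in $L^1_\loc$. Hence the left side of \eqref{e:Rellich} tends to
\[
-\int_{\{z\cdot e>0\}}\partial_e\phi=\int_P\phi\,d\Hn=\lim\int\phi\,d\omega^+.
\]
By (e), \eqref{e:upper} and the bound $|\phi_t-\phi|\le Ct$, the right side is $\int\phi\,\Theta^+(\cdot,t)\,d\omega^++o(1)$. Therefore
\[
\liminf_j\int\phi\,\big(\Theta^+(\cdot,t)-1\big)\,d\omega^+\ge0.
\]
Together with \eqref{e:upper}, this proves \eqref{e:L1}.

We have now proved \eqref{e:L1} for the rescalings of every flat sequence. By Lemma \ref{l:good}(a), any balls $B(y_j,s_j)$ with $y_j\in\Sigma_j\cap B_{30}$ and $s_j\le30$ form a flat sequence. Consequently,
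\begin{equation}\label{e:L1all}
\fint_{B(y,s)}\Big|\frac{\Theta^+(\cdot,t)}{\Theta^+(y,s)}-1\Big|\,d\omega^+=o(1),\qquad y\in\Sigma\cap B_{30},\quad0<t\le s\le30.
\end{equation}

\emph{Step 4: the area.} For $t\le1$, the function $\log\Theta^+(\cdot,t)$ is $o(1)$-steady in $B_{30}$ with respect to $\omega^+$. Indeed, take $a_{B(y,s)}=\log\Theta^+(y,\max(s,t))$, and use \eqref{e:L1all} if $s\ge t$ and (a) if $s<t$. The measure $\omega^+$ is doubling by (a). Lemma \ref{l:JN} with $p=-1$ and $q=2$, followed by (a), gives
\[
\fint_{B(y,s)}\Big|\frac{\Theta^+(y,s)}{\Theta^+(\cdot,t)}-1\Big|^2d\omega^+=o(1),\qquad y\in\Sigma\cap B_2,\quad s\le4,\quad t\le\min(s,1).
\]
Fix a large $j$. Along some sequence $t\to0$, the functions $1/\Theta^+(\cdot,t)$ converge weakly in $L^2(B_4,\omega^+)$ to some $w\ge0$. The measure $\lambda=w\,\omega^+$ satisfies
\[
\lambda(B(y,s))=(1+o(1))\frac{\omega^+(B(y,s))}{\Theta^+(y,s)}=(1+o(1))\,\alpha s^{n-1},\qquad y\in\Sigma\cap B_2,\quad s\le2.
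\]
By \eqref{e:dens}, $\sigma\le(1+o(1))\lambda$ in $B_2$. Thus $\sigma\ll\omega^+$ in $B_2$, and
\begin{equation}\label{e:area}
\sigma(B_1)\le\alpha+o(1).
\end{equation}

\emph{Step 5: the normal.} By Step 1, $\Sigma\cap B_2$ is the measure-theoretic boundary of $D^+$ in $B_2$, and by Step 4 it has finite measure. Federer's criterion and the structure theorem \cite[Chapter 5]{EG} show that $D^\pm$ split $B_2$. Condition (R1) follows from Lemma \ref{l:comp}(c).

Let $\psi\in C_c^\infty(B_1)$ with $0\le\psi\le1$. By \eqref{e:GG}, $\int\psi\,\nu\cdot e\,d\sigma\to\int_P\psi\,d\Hn$, and this limit can be made arbitrarily close to $\alpha$. Moreover,
\[
\frac14\int_{B_1}|\nu-e|^2\,d\sigma\le\sigma(B_1)-\int\psi\,\nu\cdot e\,d\sigma.
\]
Combining these facts with \eqref{e:area} gives $\sigma(B_1)\to\alpha$ and $\int_{B_1}|\nu-e|^2d\sigma\to0$. These are (R2) and (R3).
\end{proof}

\section{Application to the Two-Phase Problem}\label{s:appl}

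In the next two subsections we consider a triple in $U$ whose reference measure is $\mu=\Hn|_E$ for some Borel set $E$. We write $\theta(x,r)=\mu(B(x,r))/(\alpha r^{n-1})$.

\subsection{Recovering Ahlfors regularity}

\begin{proposition}\label{p:all}
For every $J$ there is $\kappa=\kappa(n,J)>0$ with the following property. If $\log k^\pm\in BMO_\loc(\mu)$ with constant $\kappa$, then for each compact $K\subset U$ all sufficiently small balls centered on $K\cap\Sigma$ are $J$-good. Moreover, $\mu=\Hn|_\Sigma$.
\end{proposition}

\begin{proof}
Let $J_1=J(1/2)$ be given by Theorem \ref{t:eps}. We may assume $J\ge J_1$. In a $J_1$-good ball we have $\Hn|_\Sigma\ll\mu$, so $\Sigma\setminus E$ is $\Hn$-null there and $\mu=\Hn|_\Sigma$. Hence
\begin{equation}\label{e:theta}
\tfrac12\le\theta(x,r)\le\tfrac32\qquad\text{whenever $B(x,r)$ is $J_1$-good}.
\end{equation}

\emph{Claim 1.} There is $L=L(n)\ge1$ such that the following holds. Suppose that $x\in\Sigma$, that $\overline{B(x,2Lr)}\subset U$, and that $\log k^\pm$ are $1/L$-steady in $B(x,Lr)$. If $\theta(x,r)>L$, then some $y\in\Sigma\cap B(x,Lr)$ satisfies $\mu(B(y,r))>2\mu(B(x,r))$.

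Otherwise there is a counterexample $B(x_j,r_j)$ for each $L=j$. Covering by unit balls shows that the rescaled measures satisfy $\mu_j(B_R)\le CR^n$ for $1\le R\le j$. So the rescalings form a normalized sequence. Along a subsequence, Lemma \ref{l:good}(b) gives $J_1$-good balls of radius $\rho r_j$ in the original triples, whose measure is at least $c'j\,r_j^{n-1}$. Here $\rho,c'>0$ do not depend on $j$. This contradicts \eqref{e:theta}.

\emph{Claim 2.} If $\kappa\le L^{-2}$ and $K\subset U$ is compact, then $\theta(x,r)\le L$ for all $x\in K\cap\Sigma$ and all sufficiently small $r$, uniformly in $x$.

Let $K'\subset U$ be the closed $d$-neighborhood of $K$ for some $d>0$. For small $r$, Claim 1 is available at every center in $K'\cap\Sigma$. If $\theta(x,r)>L$ with $x\in K\cap\Sigma$, we can apply it $\lfloor d/(2Lr)\rfloor$ times in succession without leaving $K'$. Each application at least doubles the measure, so
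\[
\mu(K')\ge2^{\lfloor d/(2Lr)\rfloor}L\alpha r^{n-1}.
\]
As $\mu(K')<\infty$, this is impossible for small $r$.

\emph{Claim 3.} There is $L'=L'(n,J)$ such that the following holds. Suppose that $x\in\Sigma$, that $\overline{B(x,L'r)}\subset U$, that $\log k^\pm$ are $1/L'$-steady in $B(x,L'r)$, and that $\theta(x,s)\le L$ for $s\le L'r$. If $\theta(x,r)\ge2^{-n}$, then $B(x,r)$ is $J$-good.

Indeed, counterexamples with $L'=j$ would rescale to a normalized sequence with $\mu_j(B_R)\le2^nL\alpha R^{n-1}$ for $R\le j$. This contradicts Lemmas \ref{l:comp}(d) and \ref{l:good}(b).

Now take $\kappa=\max(L,L')^{-2}$, and let $K'\subset U$ be a compact neighborhood of $K$. By Claims 2 and 3, there is $r_1>0$ such that for $x\in K'\cap\Sigma$ and $r\le r_1$,
\begin{equation}\label{e:gap}
\theta(x,r)\ge2^{-n}\ \Longrightarrow\ B(x,r)\text{ is $J$-good}\ \Longrightarrow\ \theta(x,r)\ge\tfrac12.
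\end{equation}
The last inequality gives $\theta(x,s)\ge2^{-n}$ for $r\le s\le2r$. So the bound $\theta\ge\frac12$ propagates from the radius $r$ up to $r_1$.

By \eqref{e:dens}, $\limsup_{r\to0}\theta(x,r)\ge2^{1-n}$ for $\mu$-almost every $x$. Hence $\theta(x,r)\ge\frac12$ for $\mu$-almost every $x\in K'$ and all $r\le r_1$. Every point of $K\cap\Sigma$ is a limit of such points, so it satisfies the same bound. The proposition follows from \eqref{e:gap}.
\end{proof}

\subsection{A linear estimate}

\begin{theorem}\label{t:local}
There are dimensional constants $\kappa_0,C>0$ such that the following holds. If $\mu=\Hn|_E$ and $\log k^\pm\in BMO_\loc(\mu)$ with constant $\kappa\in(0,\kappa_0]$, then $\mu=\Hn|_\Sigma$, and $D^\pm$ are $C\kappa$-chord-arc in a neighborhood of $\Sigma$.
\end{theorem}

\begin{proof}
Let $\delta_0>0$ be a small dimensional constant, fixed at the end of the proof. Choose $\kappa_0$ so small that, by Proposition \ref{p:all}, Theorem \ref{t:eps} and Lemma \ref{l:props}, the following holds locally uniformly on $\Sigma$: all small balls are $\delta_0$-regular and satisfy Lemma \ref{l:props} with $\eta=1/2$. In particular $\mu=\sigma=\Hn|_\Sigma$.

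Fix $R=2^m\ge\max(8,\kappa^{-2})$. Let $B(x,r)$ be centered on a given compact subset of $\Sigma$, with $r$ so small that these properties, and the oscillation bound $\kappa$, hold for all balls in $B(x,10Rr)$ centered on $\Sigma$. Translate and dilate so that $B(x,r)=B_1$, keeping $\sigma$ equal to Hausdorff measure. Multiply $u^\pm$ by constants so that $\fint_{B_1}\log k^\pm\,d\sigma=0$. We show that $B_1$ is $C\kappa$-regular.

\emph{Step 1: approximation by a linear function.} The means of $\log k^\pm$ over $B_s$ are $O(\kappa\log 2s)$ for $1\le s\le5R$. Lemma \ref{l:JN}, applied to $\eps_0^2\kappa^{-1}\log k^\pm$, is the usual John--Nirenberg inequality. For small $\kappa_0$ it gives
\begin{equation}\label{e:kclose}
\Big(\fint_{B_s}|k^\pm-1|^n\,d\sigma\Big)^{1/n}\le C\kappa s^{1/2},\qquad1\le s\le R.
\end{equation}
Put $v=u^+-u^-$ and $g=k^+-k^-$, so that $\Delta v=g\sigma$. Let $A_0=B_4$ and $A_i=B_{2^{i+2}}\setminus B_{2^{i+1}}$. Then, in $B_R$,
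\[
v=h-\sum_{i=0}^{m-2}w_i,\qquad w_i=\mathcal E*(g1_{A_i}\sigma),
\]
with $h$ harmonic.

By Lemma \ref{l:props}(b) and \eqref{e:kclose}, $\fint_{B_R}|h|\le CR^{3/2}$. Hence $|\nabla^2h|\le CR^{-1/2}\le C\kappa$ on $B_2$. For $i\ge1$, \eqref{e:kclose} gives $|\nabla^2w_i|\le C\kappa2^{-i/2}$ on $B_2$. Since $n(n-2)/(n-1)<n-1$, H\"older's inequality and (R2) give $\mathcal E*(|g|1_{B_4}\sigma)\le C\kappa$ everywhere. Therefore $|w_0|\le C\kappa$ and $\int|\nabla w_0|^2\le C\kappa^2$. As $v(0)=0$, there is $p\in\R^n$ such that
\begin{equation}\label{e:linear}
\sup_{B_2}|v-p\cdot z|+\|\nabla v-p\|_{L^2(B_2)}\le C\kappa.
\end{equation}

Fix $\phi\in C_c^\infty(B_2)$ with $0\le\phi\le1$ and $\phi=1$ on $B_1$. By \eqref{e:GG} and \eqref{e:linear},
\[
\int\phi k^+d\sigma=-\int_{D^+}\nabla v\cdot\nabla\phi=\int\phi\,p\cdot\nu\,d\sigma+O(\kappa).
\]
The left side is $\int\phi\,d\sigma+O(\kappa)$, so $b:=|p|\ge1/2$. With
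\[
e=p/b,\qquad\xi=\int\phi\,(1-e\cdot\nu)\,d\sigma=\frac12\int\phi|\nu-e|^2d\sigma,
\]
the same identity gives
\begin{equation}\label{e:b}
|b-1|\le C(\kappa+b\xi).
\end{equation}
Condition (R1) with constant $C\kappa$ follows from \eqref{e:linear}. Comparing it with (R1) for the $\delta_0$-regular ball $B_2$ shows that the two directions differ by at most $C(\delta_0+\kappa)$. Thus $\xi\le C(\delta_0+\kappa)^2$.

\emph{Step 2: the Rellich inequality at the boundary.} We claim that
\begin{equation}\label{e:Rellich2}
\int T\cdot\nabla\phi\le\int\phi\,(k^+)^2\,d\sigma.
\end{equation}
Let $y$ be a point of the reduced boundary of $D^+$ that is a Lebesgue point of $k^+$, with $k^+(y)>0$. Put $P_y=\nu(y)^\perp$. As $t\to0$, the functions $u^+(y+tz)/t$ are locally bounded by Lemma \ref{l:props}(b), and their Laplacians tend to $k^+(y)\Hn|_{P_y}$. Any $L^1_\loc$ limit vanishes on $\{z\cdot\nu(y)<0\}$ and differs from $k^+(y)(z\cdot\nu(y))^+$ by an entire harmonic function. So the limit equals $k^+(y)(z\cdot\nu(y))^+$.

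By (R2), the sets $(\Sigma-y)/t$ converge locally to $P_y$ in Hausdorff distance. The gradients therefore converge locally uniformly off $P_y$, and the computation \eqref{e:Lambda} gives $\Lambda(y,t)\to k^+(y)$.

Also, $\Lambda(\cdot,t)\le2\Theta^+(\cdot,t)$ is bounded by a multiple of the $\sigma$-maximal function of $k^+1_{B_4}$, which is in $L^2(\sigma)$. Letting $t\to0$ in \eqref{e:Rellich}, we obtain \eqref{e:Rellich2} by dominated convergence.

\emph{Step 3: the normal and the area.} In $D^+$ consider the Rellich field of $u^+-p\cdot z$, namely
\[
W=T+2b\nabla u^+-b^2e,\qquad|W|=|\nabla u^+-p|^2=|\nabla v-p|^2.
\]
By \eqref{e:Rellich2}, the equation $\Delta u^+=k^+\sigma$, and \eqref{e:GG},
\[
\int_{D^+}W\cdot\nabla\phi\le\int\phi\big((k^+)^2-2bk^++b^2e\cdot\nu\big)d\sigma=\int\phi\,(k^+-b)^2d\sigma-b^2\xi.
\]
The left side is $O(\kappa^2)$ by \eqref{e:linear}. Using \eqref{e:kclose} and \eqref{e:b}, we get
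\[
b^2\xi\le C\kappa^2+Cb^2\xi^2.
\]
If $\delta_0$ and $\kappa_0$ are small, the last term can be absorbed. So $\xi\le C\kappa^2$, which gives (R3).

Projection onto $e^\perp$ and (R1) give $\sigma(B_1)\ge\alpha(1-C\kappa^2)$. For a radially decreasing cutoff $\psi\le1$ supported in $B_1$, \eqref{e:GG} gives
\[
\int\psi\,e\cdot\nu\,d\sigma\le\int(\partial_e\psi)^-=\int_{e^\perp}\psi\,d\Hn\le\alpha.
\]
Letting $\psi\uparrow1_{B_1}$, we find $\sigma(B_1)\le\alpha+\xi$. This proves (R2).
\end{proof}

\subsection{Proofs of the main theorems}

Let $\Omega^\pm$ be disjoint domains with common boundary $\partial\Omega$. In $U=\R^n\setminus\{X^+,X^-\}$, define
\[
u^\pm=\mathcal E(\cdot-X^\pm)-\mathcal E*\omega^\pm.
\]
These functions are nonnegative and subharmonic, with $\Delta u^\pm=\omega^\pm$. Each is the Green function in its own domain, vanishes outside the closure of that domain, and vanishes on $\partial\Omega$ except on a polar set \cite{AG}. In particular $u^+u^-=0$ almost everywhere.

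We obtain a triple by taking $\mu=\sigma$ in Theorems \ref{t:main} and \ref{t:quant}, and $\mu=\omega^+$ in Theorem \ref{t:ratio}. In both cases $\Sigma=\partial\Omega$. Indeed, near a point of $\partial\Omega\setminus\Sigma$ both $u^\pm$ would be harmonic, nonnegative and not identically zero, and hence both would be positive. Finally, $D^\pm$ coincides with $\Omega^\pm$ in every ball to which Theorem \ref{t:eps} applies, since $u^\pm=0$ on $\Sigma$ there.

\begin{proof}[Proof of Theorem \ref{t:quant}]
By Theorem \ref{t:local}, $\Omega^\pm$ are $C\kappa$-chord-arc in a neighborhood of $\partial\Omega$. Any component of $\R^n\setminus\partial\Omega$ other than $\Omega^\pm$ would meet this neighborhood, which is impossible. So $\Omega^\pm$ split $\R^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If (ii) holds, Theorem \ref{t:quant} applies for every small $\kappa>0$ and gives (i).

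Conversely, suppose that (i) holds and that $\partial\Omega$ is compact. Then $\Omega^\pm$ are complementary vanishing chord-arc domains with Ahlfors regular boundary. For such domains, (ii) is the theorem of Kenig and Toro \cite{KT97,KT03}, stated in this form in \cite[Theorem 1.1]{BEGTZ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ratio}]
Here $\mu=\omega^+$, $k^+=1$ and $k^-=d\omega^-/d\omega^+$. Let $J_2$ be the larger of $J(1/2)$ and the number $J'(n,1)$ from Lemma \ref{l:good}(a). Let $V$ be the union of all $J_2$-good balls.

If $B(x,r)$ is $J_2$-good, then
\[
\mu(B(y,2s))\le2^{n-1/2}\mu(B(y,s))\qquad\text{for }y\in\Sigma\cap B(x,r),\ s\le r.
\]
Hence $V\cap\Sigma\subset\Gamma$. Combining this inequality with the $VMO$ hypothesis, we see that for each $J$ all sufficiently small balls centered on $\Sigma\cap B(x,r)$ are $J$-good. By Theorem \ref{t:eps}, $\Omega^\pm$ are vanishing chord-arc in $V$.

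Suppose next that $x\in\Sigma$, $\beta>0$, and that $F(r)=\mu(B(x,r))/r^\beta$ is unbounded as $r\to0$. Choose $r_j\in[1/j,1]$ with $F(r_j)\ge\frac12\sup_{[1/j,1]}F$. Then $r_j\to0$ and
\[
\mu(B(x,Rr_j))\le2R^\beta\mu(B(x,r_j)),\qquad1\le R\le1/r_j.
\]
So the rescalings at $B(x,r_j)$ form a normalized sequence.

If $x\in\Gamma$, we can take $\beta<n$. Lemmas \ref{l:comp}(d) and \ref{l:good}(b) then give $x\in V$. Thus $V\cap\Sigma=\Gamma$.

Finally, the differentiation theorem shows that $\mu$-almost every $x\in\Sigma\setminus V$ satisfies
\[
\liminf_{r\to0}\frac{\mu(B(x,r))}{r^n}>0,\qquad\lim_{r\to0}\frac{\mu(B(x,r)\cap V)}{\mu(B(x,r))}=0.
\]
At such a point we can take $\beta=n+1$. Along a subsequence, Lemma \ref{l:good}(b) gives $J_2$-good balls contained in $B(x,Rr_j)$, with $R$ fixed, that carry a fixed fraction of its measure. These balls lie in $V$, a contradiction. Hence $\mu(\Sigma\setminus V)=0$.
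\end{proof}

\begin{remark}
Theorem \ref{t:local} allows any Borel set $E$. So Theorem \ref{t:quant} and the implication (ii)$\Rightarrow$(i) remain true when $\sigma$ is replaced by a locally finite measure $\Hn|_E$ with $E\subset\partial\Omega$. For example, one may assume that $\Omega^+$ has locally finite perimeter and use the perimeter measure.
\end{remark}

\begin{remark}\label{r:sharp}
Let $\Omega^\pm$ be complementary wedges with opening angles $\pi\pm\gamma$, where $\gamma>0$ is small, and let $\rho$ be the distance to the edge. By the boundary Harnack principle, $\log k^\pm$ differs from $\mp\frac{\gamma}{\pi\pm\gamma}\log\rho$ by a continuous function. Hence $\log k^\pm\in BMO_\loc(\sigma)$ with constant $C\gamma$, whereas no ball centered on the edge is $c\gamma$-regular. So the rate in Theorem \ref{t:quant} is optimal.

The familiar cone $\{x_1^2+x_2^2=x_3^2+x_4^2\}\subset\R^4$ satisfies the hypotheses of Theorem \ref{t:ratio}. Its vertex is singular, and there $\omega^+(B_r)\approx r^4$. So $\Gamma$ can be a proper subset of $\partial\Omega$, and the strict inequality in its definition is necessary.
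\end{remark}

\appendix

\section{Proof of Lemma \ref{l:JN}}\label{s:JN}

We may assume that $B=B_1$, $\mu(B_5)=1$ and $a_{B_5}=0$. Let $\eps_0<1/(1+M)$. Suppose that $B'\subset B''\subset B_5$ are centered on $\spt\mu$ and that $\mu(B'')\le M\mu(B')$. Then some point of $B'$ avoids the exceptional sets of both balls, so
\begin{equation}\label{e:chain}
|a_{B'}-a_{B''}|\le2\eps.
\end{equation}

By \eqref{e:spheres}, for $\mu$-almost every $x\in B_2$ the function $r\mapsto\mu(B(x,r))$ is continuous on $(0,3]$ and tends to $0$ as $r\to0$. For such $x\in\spt\mu$, choose radii $3=r_0>r_1>\cdots\to0$ with
\[
\mu(B(x,r_i))=2^{-i}\mu(B(x,3)),
\]
and put $a_i=a_{B(x,r_i)}$. Since $B_1\subset B(x,3)\subset B_5$, \eqref{e:chain} gives $|a_0|\le2\eps$ and $|a_{i+1}-a_i|\le2\eps$. If $x$ is also a point of approximate continuity of $f$, then $\limsup_i|a_i-f(x)|\le\eps$.

For $j\ge0$ set
\[
t_j=(2n+2)j\eps,\qquad E_j=\{f>t_j\}\cap B_{1+2^{-j}},\qquad d_j=2^{-j-1}.
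\]
For $x\in E_{j+1}$ as above, let $i$ be the first index with $a_i>t_j+2\eps$, and put $B^x=B(x,r_i)$. Then $a_i\le t_j+4\eps$. Since $a_i\le2(i+1)\eps$, we also have $i>(n+1)j$. Therefore
\[
\mu(B^x\cap\{f>t_{j+1}\})\le\eps\mu(B^x)\le2\eps\,\mu(B^x\cap\{f>t_j\}),\qquad\mu(B^x)\le2^{-(n+1)j}.
\]

If $B^x$ has radius at most $d_j$, it lies in $B_{1+2^{-j}}$. By Besicovitch's theorem and the first inequality, the set of such points $x$ has measure at most $C\eps\mu(E_j)$. The remaining points are covered by $Cd_j^{-n}$ balls $B(x,d_j)\subset B^x$. By the second inequality, they form a set of measure at most $C2^{-j}$. Thus
\[
\mu(E_{j+1})\le C\eps\,\mu(E_j)+C2^{-j}.
\]
If $C\eps_0\le1/4$, induction gives $\mu(E_j)\le C2^{-j}$. The same argument applies to $-f$. This proves the distributional estimate, and the last assertion follows by integration.\qed

\begin{thebibliography}{BEGTZ}

\bibitem[ACF]{ACF} H. W. Alt, L. A. Caffarelli and A. Friedman, \emph{Variational problems with two phases and their free boundaries}, Trans. Amer. Math. Soc. 282 (1984), 431--461.

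\bibitem[AFP]{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford Univ. Press, 2000.

\bibitem[AG]{AG} D. H. Armitage and S. J. Gardiner, \emph{Classical potential theory}, Springer, 2001.

\bibitem[AM]{AM} J. Azzam and M. Mourgoglou, \emph{Tangent measures of elliptic measure and applications}, Anal. PDE 12 (2019), 1891--1941.

\bibitem[AMT]{AMT} J. Azzam, M. Mourgoglou and X. Tolsa, \emph{Mutual absolute continuity of interior and exterior harmonic measure implies rectifiability}, Comm. Pure Appl. Math. 70 (2017), 2121--2163.

\bibitem[AMTV]{AMTV} J. Azzam, M. Mourgoglou, X. Tolsa and A. Volberg, \emph{On a two-phase problem for harmonic measure in general domains}, Amer. J. Math. 141 (2019), 1259--1279.

\bibitem[Bad]{Bad} M. Badger, \emph{Flat points in zero sets of harmonic polynomials and harmonic measure from two sides}, J. London Math. Soc. 87 (2013), 111--137.

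\bibitem[BET]{BET} M. Badger, M. Engelstein and T. Toro, \emph{Structure of sets which are well approximated by zero sets of harmonic polynomials}, Anal. PDE 10 (2017), 1455--1495.

\bibitem[BEGTZ]{BEGTZ} S. Bortz, M. Engelstein, M. Goering, T. Toro and Z. Zhao, \emph{Two phase free boundary problem for Poisson kernels}, arXiv:1908.03033.

\bibitem[BH]{BH} S. Bortz and S. Hofmann, \emph{A singular integral approach to a two phase free boundary problem}, Proc. Amer. Math. Soc. 144 (2016), 3959--3973.

\bibitem[EG]{EG} L. C. Evans and R. F. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.

\bibitem[JK]{JK} D. Jerison and C. Kenig, \emph{The logarithm of the Poisson kernel of a $C^1$ domain has vanishing mean oscillation}, Trans. Amer. Math. Soc. 273 (1982), 781--794.

\bibitem[KPT]{KPT} C. Kenig, D. Preiss and T. Toro, \emph{Boundary structure and size in terms of interior and exterior harmonic measures in higher dimensions}, J. Amer. Math. Soc. 22 (2009), 771--796.

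\bibitem[KT97]{KT97} C. Kenig and T. Toro, \emph{Harmonic measure on locally flat domains}, Duke Math. J. 87 (1997), 509--551.

\bibitem[KT99]{KT99} C. Kenig and T. Toro, \emph{Free boundary regularity for harmonic measures and Poisson kernels}, Ann. of Math. 150 (1999), 369--454.

\bibitem[KT03]{KT03} C. Kenig and T. Toro, \emph{Poisson kernel characterization of Reifenberg flat chord arc domains}, Ann. Sci. \'Ecole Norm. Sup. 36 (2003), 323--401.

\bibitem[KT06]{KT06} C. Kenig and T. Toro, \emph{Free boundary regularity below the continuous threshold: 2-phase problems}, J. Reine Angew. Math. 596 (2006), 1--44.

\bibitem[Ler]{Ler} A. K. Lerner, \emph{On the John--Str\"omberg characterization of BMO for nondoubling measures}, Real Anal. Exchange 28 (2002/03), 649--660.

\bibitem[LV91]{LV91} J. L. Lewis and A. Vogel, \emph{On pseudospheres}, Rev. Mat. Iberoamericana 7 (1991), 25--54.

\bibitem[LV02]{LV02} J. L. Lewis and A. Vogel, \emph{A symmetry theorem revisited}, Proc. Amer. Math. Soc. 130 (2002), 443--451.

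\bibitem[MMNO]{MMNO} J. Mateu, P. Mattila, A. Nicolau and J. Orobitg, \emph{BMO for nondoubling measures}, Duke Math. J. 102 (2000), 533--565.

\bibitem[Mat]{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge Univ. Press, 1995.

\bibitem[PT]{PT} M. Prats and X. Tolsa, \emph{The two-phase problem for harmonic measure in VMO}, arXiv:1904.00751.

\bibitem[Str]{Str} J.-O. Str\"omberg, \emph{Bounded mean oscillation with Orlicz norms and duality of Hardy spaces}, Indiana Univ. Math. J. 28 (1979), 511--544.

\bibitem[TT]{TT} X. Tolsa and T. Toro, \emph{The two-phase problem for harmonic measure in VMO and the chord-arc condition}, arXiv:2209.14346.

\end{thebibliography}

\end{document}
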